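\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Bin}{Bin}

\title{Sharp thresholds in matroids\\ and a characterisation of erasure capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke proved
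that doubly transitive linear codes of constant rate achieve capacity on the
erasure channel, and asked how far the symmetry hypothesis can be weakened.
Their proof rests on the sharp threshold theorem for Boolean functions with
small influences. That theorem gives no information when the rate is
polynomially close to $0$ or $1$.

We characterise the linear codes that achieve erasure capacity, in the sense
that the receiver's residual uncertainty is negligible. The characterisation
holds over every field, at every rate and with no symmetry assumption. There
are exactly two obstructions: a set of coordinates may carry less than its
share of the dimension, or the recovery of a typical symbol may be triggered
by a coordinate from a short predictable list. In particular, a transitive
code of rate $R$ achieves capacity under symbol decoding whenever
$\min(R,1-R)\Delta\to\infty$, where $\Delta$ is the smallest size of an orbit
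of a point stabiliser on the other points. No weaker condition on $R$ and
$\Delta$ suffices.

The main tool is a theorem of Kahn--Kalai--Linial type for the closure
operator of an arbitrary matroid, with constants that do not depend on the
density.
\end{abstract}

\section*{Introduction}

A word of a linear code is sent through a channel that delivers each symbol
independently with probability $p$ and erases the others. If the code has rate
$R$ then decoding requires $p$ to be at least about $R$, and the code achieves
capacity if this is also enough. Random codes have this property, but it was
long unknown for the classical algebraic codes.

Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke
\cite{KKMPSU} proved that every sequence of doubly transitive codes with rates
converging in $(0,1)$ achieves capacity under symbol decoding. The event that
a given symbol can be recovered is increasing and symmetric, so it has a sharp
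threshold \cite{KKL,Tal,FK}, and the area theorem \cite{AKB} places the
threshold at $R$. They asked to what extent their hypotheses can be relaxed.
Kumar, Calderbank and Pfister \cite{KCP} replaced double transitivity by
transitivity with large stabiliser orbits. Further families of
capacity-achieving codes have since been found; see \cite{IU,NK,PSZ}.

This theory leaves two questions open.
\begin{itemize}
\item \emph{Necessity.} Symmetry is only a sufficient condition. What
distinguishes the codes that achieve capacity from those that do not?
\item \emph{Extreme rates.} When $R\to0$ or $R\to1$, the threshold must be
sharp relative to $\min(R,1-R)$. At such densities small influences do not
force a sharp threshold. The known results here, such as
\cite{ASW,SS,BHSS} for Reed--Muller codes of sufficiently low or high degree,
use the algebra of a particular family. Is there a general criterion?
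\end{itemize}

\subsection*{Main contribution}

We answer both questions, with capacity measured by the receiver's residual
uncertainty. The underlying result is a sharp threshold theorem for matroids
that is uniform in the density. Its main consequences are the following.
\begin{itemize}
\item We give a necessary and sufficient condition for an arbitrary sequence
of linear codes to achieve erasure capacity, whatever their rates.
\item We extend the criterion of Kumar, Calderbank and Pfister from constant
rates to the full range of rates in which it can hold.
\item For intransitive codes with large stabiliser orbits, we show that
capacity is decided by the dimensions of the projections onto unions of
orbits.
\end{itemize}
Our notion of capacity agrees with capacity under symbol decoding for
transitive codes, and for all codes with rate bounded away from $0$. We obtain
results on block decoding only under an assumption on the minimum distance.

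\subsection*{Structure of the paper}

There are three parts. Part \ref{part:results} states the results and compares
them with earlier work. Part \ref{part:sharp} proves the sharp threshold
theorem. Part \ref{part:cap} deduces the results on codes and gives examples
showing that the hypotheses are needed. Apart from notation and elementary
identities, it uses only the statement of that theorem.

\part{Results}\label{part:results}

Section \ref{sec:codes} describes the characterisation of capacity and its
consequences for symmetric codes. Section \ref{sec:matroids} states the
threshold theorem behind it. Logarithms are natural, $1/\log(2/0)$ means $0$,
and $C$ denotes an absolute constant that may change between statements.

\section{Capacity on the erasure channel}\label{sec:codes}

Consider a linear code of dimension $k$, over any field, with coordinate set
$V$ of size $N$. We assume $0<k<N$ and write
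\[ R=k/N,\qquad \theta=\min(R,1-R). \]
For $A\subset V$, let $\rk(A)$ be the dimension of the projection of the code
onto $A$, and let $\cl(A)$ be the set of coordinates whose symbols are
determined by those in $A$. These are the rank and closure functions of a
matroid. We use nothing else about the code, so our results hold for all
matroids.

\subsection{The gap to capacity}

Let $X_p\subset V$ contain each element independently with probability $p$. A
receiver who sees the symbols in $X_p$ is left with an affine space of
possible codewords, of dimension $k-\rk(X_p)$.

\begin{defn}
The \emph{gap} of the code is
\[ \gamma=\frac{k-\E\,\rk(X_R)}{\theta N}. \]
A sequence of codes \emph{achieves capacity} if $\gamma\to0$.
\end{defn}

Normalising by $\theta N=\min(k,N-k)$ keeps the definition meaningful at
extreme rates, as in the work of Abbe, Shpilka and Wigderson \cite{ASW}.

To compare this with error probabilities, let $\phi(p)$ be the probability
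that a uniformly random symbol cannot be recovered, given that it is erased.
A sequence achieves capacity \emph{under symbol decoding} if
$\phi(R+\eps\theta)\to0$ for every $\eps\in(0,1)$, and \emph{under block
decoding} if $\P(\rk(X_{R+\eps\theta})<k)\to0$ for every such $\eps$. Lemma
\ref{lem:notions} shows that
\[ \text{block decoding}\quad\Longrightarrow\quad\gamma\to0
   \quad\Longrightarrow\quad\text{symbol decoding}. \]
The first implication reverses if the minimum distance is $\Omega(N-k)$. The
second reverses if the codes are transitive or if $R$ is bounded away
from $0$.

\subsection{Two obstructions}

A code fails to achieve capacity if its dimension is spread unevenly, as in a
direct sum of two codes of different rates. This is measured by our first
parameter.

\begin{defn}
The \emph{imbalance} of the code is
$\displaystyle \beta=\max_{L\subset V}\frac{R|L|-\rk(L)}{\theta N}$.
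\end{defn}

A code also fails if recovery is a local matter, as in a direct sum of many
short codes. To measure this, reveal the coordinates other than $u$ in a
uniformly random order. The \emph{pivot} $\pi_u$ is the coordinate whose
arrival first determines the symbol at $u$. There is no pivot if that symbol
is always zero or is never determined by the others, that is, if $u$ is a loop
or a coloop.

\begin{defn}
For $q\in(0,1]$, the \emph{locality at density $q$} is
\[ \lambda_q=\frac1N\sum_{u\in V}\lambda_q(u),\qquad\text{where}\quad
   \lambda_q(u)=\max_{O\subset V,\ |O|\le1/q}\P(\pi_u\in O). \]
The \emph{locality} of the code is $\lambda=\lambda_\theta$.
\end{defn}

Thus $\lambda$ is small if the pivot of a typical coordinate cannot be guessed
from a list of length $1/\theta$. It depends only on the pairwise quantities
$\P(\pi_u=v)$, and does not refer to the time at which recovery occurs. Our
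main theorem says that there are no further obstructions.

\begin{thm}\label{thm:main}
Every linear code, and more generally every matroid, with $0<k<N$ satisfies
\[ \max\Big(\beta,\frac{\lambda^2}{16}\Big)\ \le\ \gamma\ \le\
   \sqrt{2\beta}+\frac{C}{(\log(2/\lambda))^{1/4}}. \]
In particular, a sequence of linear codes, with arbitrary rates and over
arbitrary fields, achieves capacity if and only if $\beta\to0$ and
$\lambda\to0$.
\end{thm}

\subsection{Symmetric codes}

Let $G$ be a group of permutations of $V$ that preserve $\rk$, for example the
permutation group of the code. Let $\Delta$ be the smallest size of an orbit
of a stabiliser $G_u$ on $V\setminus\{u\}$, over all $u\in V$. The law of
$\pi_u$ is invariant under $G_u$, so $\P(\pi_u=v)\le1/\Delta$ and
\begin{equation}\label{eq:orbit}
\lambda\le\frac1{\theta\Delta}.
\end{equation}
We call the code \emph{transitive} if $G$ can be chosen to be transitive. In
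this case we have a better bound on the gap.

\begin{thm}\label{thm:trans}
Every transitive code or matroid with $0<k<N$ satisfies
\[ \gamma\le\frac{C}{\log(2/\lambda)}\le\frac{C}{\log(1+\theta\Delta)}. \]
\end{thm}

At constant rate, the bound $O(1/\log\Delta)$ is that of Kumar, Calderbank and
Pfister \cite{KCP}. For small $\theta$, the inequality of Talagrand \cite{Tal}
that they use bounds the relative width of the threshold by
$O(\log(1/\theta)/\log\Delta)$. This is useful only when
$\theta=\Delta^{-o(1)}$. Theorem \ref{thm:trans} requires only
$\theta\Delta\to\infty$, and Example \ref{eg:short} shows that this condition
cannot be weakened.

For instance, the theorem applies to any tensor product of doubly transitive
codes of lengths at least $n$ with $\theta n\to\infty$, since then
$\Delta\ge n-1$. The case of one factor includes Reed--Muller and extended
primitive BCH codes. It also applies to any isomorphism-invariant matroid on
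the edges of $K_n$ whose rank and corank are both $\omega(n)$, since then
$\Delta=2(n-2)$ for $n\ge7$.

Without transitivity, large stabiliser orbits reduce the problem to a
dimension count.

\begin{cor}\label{cor:intrans}
Suppose that a sequence of codes has symmetry groups $G$, not necessarily
transitive, with $\theta\Delta\to\infty$. Then it achieves capacity if and
only if $\rk(L)\ge R|L|-o(\theta N)$, uniformly over all unions $L$ of orbits
of $G$.
\end{cor}

\section{Sharp thresholds in matroids}\label{sec:matroids}

For a matroid on $V$ and $u\in V$, let $f_u(A)$ be the indicator that
$u\in\cl(A\setminus\{u\})$, and let $h_u(p)=\E f_u(X_p)$. In the language of
cooperative games, $\P(\pi_u=v)$ is the Shapley value of $v$ for $f_u$.

Kalai \cite{Kal} proved that the threshold interval of an increasing Boolean
function has length $o(1)$ if and only if all its Shapley values are $o(1)$.
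Kalai and Lifshitz \cite{KL} gave a logarithmic quantitative form. For
transitive codes of constant rate, the characterisation in Theorem
\ref{thm:main} follows from Kalai's theorem and the area theorem.

At a small density $q$ one wants an interval of length $o(q)$, and for general
increasing functions the corresponding criterion is false. The theorems of
Friedgut and Bourgain \cite{Fri} show that one must instead control the effect
of planting any bounded set of coordinates. The criterion can even fail for an
individual function $f_u$; see Example \ref{eg:paths}. We show that it does
hold on average over the elements of any matroid.

\begin{thm}\label{thm:sharp}
For every matroid on $N$ elements and every $q\in(0,3/4]$,
\[ \frac1{qN}\sum_{u\in V}\int_0^q h_u(p)\big(1-h_u(p)\big)\,dp\ \le\
   \frac{C}{\log(2/\lambda_q)}. \]
\end{thm}

Equivalently, if the average variance on the left is at least $\eps$, then
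lists of length $1/q$ capture the pivots with average probability at least
$e^{-C/\eps}$. This is the same exponential dependence as in the KKL theorem
\cite{KKL}, with no loss as $q\to0$.

\part{Sharp thresholds}\label{part:sharp}

This part proves Theorem \ref{thm:sharp}. The idea is that planting a set $S$
has no effect when $S$ already lies in the closure of the random set. This
event can have constant probability even when $p$ is tiny. Consequently,
planting $S$ can help to recover $u$ only if the recovery of $u$ is correlated
with that of some element of $S$.

Section \ref{sec:hyp} uses hypercontractivity to bound the Fourier weight on
sets whose planting has little effect. Section \ref{sec:corr} makes the above
observation precise, and shows that only $O(1/q)$ elements are noticeably
correlated with $u$. Section \ref{sec:proof} combines these results.

\subsection*{Notation}

We write $A+v$ for $A\cup\{v\}$ and $A-v$ for $A\setminus\{v\}$. For a
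function $f$ on subsets of $V$, let $D_vf(A)=f(A+v)-f(A-v)$.

We couple the random sets by taking independent uniform \emph{clocks}
$U_v\in[0,1]$ and setting $X_p=\{v:U_v\le p\}$. The \emph{recovery time}
$\tau_u$ is the least $p$ with $f_u(X_p)=1$, or $1$ if $u$ is a coloop. Thus
$h_u(p)=\P(\tau_u\le p)$ for $p<1$. Almost surely, $\pi_u=v$ if and only if
$D_vf_u(X_{U_v})=1$.

For $u\ne v$ and $B=A-u-v$ we have
\begin{equation}\label{eq:sym}
D_vf_u(A)=\rk(B+u)+\rk(B+v)-\rk(B)-\rk(B+u+v)=D_uf_v(A).
\end{equation}
So the influences $I_{uv}(p)=\E\,D_vf_u(X_p)$ are symmetric in $u$ and $v$,
with $I_{uu}=0$. The Margulis--Russo formula
$\frac{d}{dp}\E f(X_p)=\sum_v\E\,D_vf(X_p)$, and conditioning on $U_v$, give
\begin{equation}\label{eq:russo}
h_u'(p)=\sum_vI_{uv}(p)\qquad\text{and}\qquad
\P(\pi_u=v)=\int_0^1I_{uv}(p)\,dp.
\end{equation}
As $D_u\rk=1-f_u$, the same formula gives the area theorem of \cite{AKB}:
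\begin{equation}\label{eq:area}
\frac{d}{dp}\E\,\rk(X_p)=\sum_u\big(1-h_u(p)\big)=N\phi(p),
\qquad\text{and so}\qquad \sum_u\E\tau_u=k.
\end{equation}
The union of $j$ independent copies of $X_p$ has density at most $jp$. Hence
$1-h_u(s)\le(1-h_u(p))^j$ for $s\ge jp$, and if $h_u(p)>0$ then
\begin{equation}\label{eq:tail}
\int_p^1\big(1-h_u(s)\big)\,ds\le p\,\frac{1-h_u(p)}{h_u(p)}.
\end{equation}

For fixed $p\in(0,1)$, norms and inner products refer to the law of $X_p$. Put
$\sigma^2=p(1-p)$ and $\chi_S(A)=\prod_{v\in S}(\one_{v\in A}-p)/\sigma$, and
expand $f=\sum_S\hat f(S)\chi_S$ in this orthonormal basis. Let $D_S$ be the
composition of the $D_v$ for $v\in S$. The \emph{generalised influences} of
$f$ are
\begin{equation}\label{eq:gen}
\mathrm{I}_S(f)=\|D_Sf\|_2^2=\sigma^{-2|S|}\sum_{T\supset S}\hat f(T)^2.
\end{equation}

We use Harris's inequality \cite{Har} in the form that two bounded functions
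of the clocks that are both increasing, or both decreasing, have non-negative
covariance.

\section{Hypercontractivity and planting}\label{sec:hyp}

We need the hypercontractive inequality of Keevash, Lifshitz, Long and Minzer
\cite[Theorem 1.3]{KLLM}. They state it for $p\le1/2$, and the other values of
$p$ follow by taking complements.

\begin{thm}[\cite{KLLM}]\label{thm:kllm}
If $\mathrm{I}_S(g)\le b$ for all $S\subset V$, including $S=\emptyset$, then
\[ \Big\|\sum_S5^{-|S|}\hat g(S)\chi_S\Big\|_4^4\le b\,\|g\|_2^2. \]
\end{thm}

The next lemma follows the proof of the sharp form of Bourgain's theorem in
\cite{KLLM}, which applies this inequality to each derivative. We need it for
a general down-closed family in place of a truncation by degree.

\begin{lem}\label{lem:low}
Let $0<p\le3/4$, let $f$ be an increasing $\{0,1\}$-valued function, and let
$\F$ be a down-closed family of sets of size at most $d$. Suppose that
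$\E[f(X_p\cup S)-f(X_p)]\le b$ for all $S\in\F$. Then
\[ \sum_{\emptyset\ne S\in\F}\hat f(S)^2\le
   22^d\,b^{1/3}\,\sigma^2\sum_v\E\,D_vf(X_p). \]
\end{lem}

\begin{proof}
Let $S\in\F$ be non-empty. We have $|D_Sf|\le2^{|S|}$, and by monotonicity
$D_Sf(X_p)=0$ unless $f(X_p\cup S)\ne f(X_p\setminus S)$. This last event is
independent of $X_p\cap S$. If it holds and $X_p\cap S=\emptyset$, then
$f(X_p\cup S)-f(X_p)=1$. So it has probability at most
$(1-p)^{-|S|}b\le4^db$, and
\[ \mathrm{I}_S(f)\le16^db. \]

Fix $v$, and let $g=g_v$ be the part of the Fourier expansion of $D_vf$ on the
sets $T$ with $v\notin T$ and $T+v\in\F$. As $\F$ is down-closed,
\eqref{eq:gen} shows that $\mathrm{I}_S(g)=0$ unless $v\notin S$ and
$S+v\in\F$. In that case $\mathrm{I}_S(g)\le\mathrm{I}_{S+v}(f)\le16^db$.

Multiplying each coefficient $\hat g(T)$ by $5^{|T|}$ increases the
generalised influences and the squared $2$-norm by factors of at most $25^d$.
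Theorem \ref{thm:kllm} therefore gives
$\|g\|_4^4\le10^{4d}\,b\,\|g\|_2^2$. Since $D_vf$ is $\{0,1\}$-valued,
H\"older's inequality gives
\[ \|g\|_2^8=\langle g,D_vf\rangle^4\le\|g\|_4^4\,(\E\,D_vf)^3
   \le10^{4d}\,b\,\|g\|_2^2\,(\E\,D_vf)^3. \]
As $10^{4/3}<22$, we obtain $\|g_v\|_2^2\le22^db^{1/3}\,\E\,D_vf$. The lemma
follows from $\sum_{S\in\F}|S|\hat f(S)^2=\sigma^2\sum_v\|g_v\|_2^2$.
\end{proof}

\section{Correlations in the closure}\label{sec:corr}

Throughout this section we fix $Q\in(0,1]$. Let $A_v(p)$ be the indicator that
$v\in\cl(X_p)$, and let $a_v(p)=\E A_v(p)\ge h_v(p)$. Let
\[ T_v=\int_0^Q\big(1-A_v(p)\big)\,dp \]
be the time at which $v$ enters the closure, truncated at $Q$. We measure the
correlation between $u$ and $v$ by
\begin{equation}\label{eq:cov}
c(u,v)=\Cov(T_u,T_v)=\int_0^Q\!\!\int_0^Q\Cov\big(A_u(t),A_v(s)\big)\,ds\,dt.
\end{equation}
Each $A_v(p)$ is decreasing in the clocks, so the integrand is non-negative.

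\subsection{Planting uncorrelated elements}

Our first lemma bounds the effect of planting a set in terms of pairwise
correlations. The reduction to pairs is Newman's covariance argument for
associated random variables \cite{New}.

\begin{lem}\label{lem:plant}
Let $p,\delta>0$ with $p+2\delta\le Q$. For all $u\in V$ and $S\subset V-u$,
\[ (1-p)\,\E\big[f_u(X_p\cup S)-f_u(X_p)\big]\ \le\
   a_u(p+2\delta)-a_u(p)+
   \frac{\sum_{v\in S}c(u,v)}{\delta^2\prod_{v\in S}a_v(p)}. \]
\end{lem}

\begin{proof}
Let $B$ be the indicator that $u\in\cl(X_p\cup S)$. If $u\in X_p$ then
$B=A_u(p)=1$. Otherwise $B-A_u(p)=f_u(X_p\cup S)-f_u(X_p)$, which does not
depend on $U_u$. So the left side of the inequality equals $\E B-a_u(p)$.

Take $s\in[p,p+\delta]$ and $t\in[p+\delta,p+2\delta]$, and put
$A_S=\prod_{v\in S}A_v(s)$. If $B=A_S=1$ then $X_p\cup S\subset\cl(X_s)$, so
$u\in\cl(X_s)\subset\cl(X_t)$. Thus $BA_S\le A_u(t)A_S$, and Harris's
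inequality gives
\[ \E B\cdot\E A_S\le\E[A_u(t)A_S]=a_u(t)\,\E A_S+\Cov\big(A_u(t),A_S\big). \]
The function $\sum_vy_v-\prod_vy_v$ is increasing on $\{0,1\}^S$. So Harris's
inequality also gives
\[ \Cov\big(A_u(t),A_S\big)\le\sum_{v\in S}\Cov\big(A_u(t),A_v(s)\big),
   \qquad\text{as well as}\qquad \E A_S\ge\prod_{v\in S}a_v(p). \]
Hence
\[ \E B\le a_u(p+2\delta)+
   \frac{\sum_{v\in S}\Cov(A_u(t),A_v(s))}{\prod_{v\in S}a_v(p)}. \]
Now average over $s$ and $t$ and apply \eqref{eq:cov}.
\end{proof}

\subsection{Few elements are correlated}

Next we show that the average of $T_v$ over any set much larger than $1/Q$ is
concentrated. The reason is that if many elements are in the closure only
because of $y$, then one of them soon arrives and makes $y$ redundant. The
argument is in the spirit of Aldous's weak concentration bound for increasing
set-valued processes \cite{Ald}.

\begin{lem}\label{lem:var}
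For every $O\subset V$ we have $\Var\big(\sum_{v\in O}T_v\big)\le4Q|O|$.
\end{lem}

\begin{proof}
Let $Z=\sum_{v\in O}T_v=\int_0^Q|O\setminus\cl(X_p)|\,dp$. For $y\in V$ put
\[ Z_y=\int_0^Q|O\setminus\cl(X_p-y)|\,dp,\qquad
   n_y(p)=\big|O\cap\big(\cl(X_p+y)\setminus\cl(X_p-y)\big)\big|. \]
Neither depends on $U_y$. The Efron--Stein inequality \cite{ES} gives
\[ \Var Z\le\sum_y\E(Z_y-Z)^2,\qquad\text{where}\quad
   Z_y-Z=\int_0^Q\one_{U_y\le p}\,n_y(p)\,dp. \]

Let $\G_p$ be the $\sigma$-algebra generated by $(X_s)_{s\le p}$. We claim that
for $p<1$,
\begin{equation}\label{eq:claim}
\E\Big[\int_p^1n_y(s)\,ds\ \Big|\ \G_p\Big]\le2.
\end{equation}
The element $y$ itself contributes at most $1$. Suppose that $v\ne y$ is
counted by $n_y(s)$, where $s\ge p$. Then $v\notin X_s$, so $U_v>p$, and
$D_yf_v(X_s)=1$. By \eqref{eq:sym} we have $D_vf_y(X_s)=1$.

The process $s\mapsto D_vf_y(X_s)$ does not involve $U_v$. Given $\G_p$, on the
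event $U_v>p$, the clock $U_v$ is uniform on $(p,1]$ and independent of the
others. So the contribution of $v$ to \eqref{eq:claim} is at most
\[ \one_{U_v>p}\int_p^1\P\big(D_vf_y(X_s)=1\mid\G_p\big)\,ds
   =\one_{U_v>p}\,(1-p)\,\P(\pi_y=v\mid\G_p). \]
As $y$ has at most one pivot, these contributions sum to at most $1$. This
proves \eqref{eq:claim}.

Since $\one_{U_y\le p}\,n_y(p)$ is $\G_p$-measurable, we deduce
\[ \E(Z_y-Z)^2
   =2\int_0^Q\E\Big[\one_{U_y\le p}\,n_y(p)\int_p^Qn_y(s)\,ds\Big]dp
   \le4\int_0^Qp\,\E n_y(p)\,dp. \]
By the Margulis--Russo formula,
$\sum_y\E n_y(p)=\frac{d}{dp}\E|O\cap\cl(X_p)|$. Summing over $y$ and using
$p\le Q$ gives the lemma.
\end{proof}

\begin{cor}\label{cor:few}
For every $u\in V$ and $\kappa>0$, at most $1/(\kappa^2Q)$ elements $v$ satisfy
$c(u,v)\ge\kappa Q^2$.
\end{cor}

\begin{proof}
Let $O$ be the set of such elements. As $T_u\in[0,Q]$, its variance is at most
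$Q^2/4$. By Cauchy--Schwarz and Lemma \ref{lem:var},
\[ \kappa Q^2|O|\le\Cov\Big(T_u,\sum_{v\in O}T_v\Big)\le\frac Q2\sqrt{4Q|O|},\]
which rearranges to the stated bound.
\end{proof}

\section{The sharp threshold theorem}\label{sec:proof}

We now divide the spectrum of $f_u$ into three parts. Sets that contain an
element correlated with $u$ are paid for by the locality. Sets that are
reasonably likely to lie in the closure are handled by Lemmas \ref{lem:low}
and \ref{lem:plant}. For the remaining sets we use the symmetry of $I_{uv}$,
which is where the average over $u$ is needed.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $\lambda_q=0$ then every element is a loop or a coloop, and the left side
vanishes. Otherwise put $\xi=\lambda_q^{1/13}$. The left side is at most $1/4$,
so by taking $C$ large we may assume $\xi^2\le1/8$. Set
\[ Q=\tfrac43q,\qquad\delta=\xi^2Q,\qquad d=\tfrac1{20}\log(1/\xi). \]
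Then $q+2\delta\le Q\le1$.

For each $u$ let $O_u=\{v:c(u,v)\ge\xi^6Q^2\}$. By Corollary \ref{cor:few} we
have $|O_u|\le\xi^{-12}/q$. As $\lfloor1/q\rfloor\ge1/(2q)$, we can cover $O_u$
by at most $3\xi^{-12}$ sets of size at most $1/q$. Hence
\begin{equation}\label{eq:local}
\frac1N\sum_u\P(\pi_u\in O_u)\le3\xi^{-12}\lambda_q=3\xi.
\end{equation}

Call $p\in(0,q]$ \emph{good for $u$} if $a_u(p+2\delta)-a_u(p)\le\xi$. Since
$a_u$ is increasing with values in $[0,1]$, we have
$\int_0^q(a_u(p+2\delta)-a_u(p))\,dp\le2\delta$. So the other values of $p$
form a set of measure at most $2\delta/\xi\le3\xi q$. They contribute at most
$\xi q$ to $\int_0^qh_u(1-h_u)$.

Now fix $u$ and a good $p$. By \eqref{eq:sym}, the function $f_u$ does not
depend on any coloop, so we omit coloops from the sets $S$ and the sums over
$v$ below. Every other element has $h_v(p)>0$, and we give it the weight
\[ w_v(p)=1+\log\big(1/h_v(p)\big)\ge1. \]
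Let $\F$ be the family of sets $S\subset V\setminus(O_u+u)$ with
$\sum_{v\in S}w_v(p)\le d$. It is down-closed, and each $S\in\F$ has $|S|\le d$
and $\prod_{v\in S}a_v(p)\ge e^{-d}$. For such $S$, Lemma \ref{lem:plant} gives
\[ \E\big[f_u(X_p\cup S)-f_u(X_p)\big]\le4\big(\xi+de^d\xi^2\big)\le8\xi, \]
using $de^d\le e^{2d}\le1/\xi$. We may therefore apply Lemma \ref{lem:low} with
$b=8\xi=8e^{-20d}$, for which $22^db^{1/3}\le2e^{-3d}\le1/d$.

Any set outside $\F$ with $\hat f_u(S)\ne0$ meets $O_u$ or has weight greater
than $d$. Also $\sum_{S\ni v}\hat f_u(S)^2=\sigma^2I_{uv}(p)$ by
\eqref{eq:gen}, and $\sigma^2\le q$. Hence, at the density $p$,
\[ h_u(1-h_u)=\sum_{S\ne\emptyset}\hat f_u(S)^2\le
   \frac qd\sum_vI_{uv}+q\sum_{v\in O_u}I_{uv}+\frac qd\sum_vw_vI_{uv}. \]

We integrate over the good values of $p$, sum over $u$ and divide by $qN$. All
terms on the right are non-negative, so we may extend their integrals to
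$(0,1)$. By \eqref{eq:russo}, the first term contributes at most $1/d$. By
\eqref{eq:russo} and \eqref{eq:local}, the second contributes at most $3\xi$.
For the third, symmetry gives $\sum_uI_{uv}=h_v'$, and
\[ \int_0^1w_v(p)\,h_v'(p)\,dp\le\int_0^1\big(1+\log(1/x)\big)\,dx=2, \]
so it contributes at most $2/d$. Including the values of $p$ that are not good,
the total is at most
\[ 4\xi+\frac3d\le\frac4d=\frac{1040}{\log(1/\lambda_q)}. \]
As $\lambda_q\le1/2$, this is at most $C/\log(2/\lambda_q)$.
\end{proof}

\part{Erasure capacity}\label{part:cap}

We now return to codes. Section \ref{sec:gap} records the basic properties of
the gap. Section \ref{sec:char} proves Theorem \ref{thm:main}. Section
\ref{sec:symm} treats symmetric codes and gives the examples.

\section{Properties of the gap}\label{sec:gap}

By \eqref{eq:area}, the gap measures how far the recovery times are from $R$:
\begin{equation}\label{eq:gap}
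\gamma\theta N=\sum_u\E(\tau_u-R)_+=\sum_u\E(R-\tau_u)_+
=\frac12\sum_u\E|\tau_u-R|.
\end{equation}
The next lemma allows us to assume $R\le1/2$.

\begin{lem}\label{lem:dual}
A matroid and its dual have the same $\theta$, $\gamma$, $\beta$ and $\lambda$.
\end{lem}

\begin{proof}
The dual has rate $1-R$ and rank function
$\rk^*(L)=|L|-k+\rk(V\setminus L)$. So
\[ (1-R)|L|-\rk^*(L)=R|V\setminus L|-\rk(V\setminus L), \]
and $\beta$ is unchanged. The same formula gives
$f_u^*(A)=1-f_u(V\setminus A)$. If we run the dual with the clocks $1-U_v$,
its recovery times are therefore $1-\tau_u$ and its pivots are $\pi_u$. Thus
$\lambda$ is unchanged, and so is $\gamma$ by \eqref{eq:gap}.
\end{proof}

We can also justify the comparison with error probabilities made in Section
\ref{sec:codes}. We write $d_{\min}$ for the minimum distance.

\begin{lem}\label{lem:notions}
Let $\eps\in(0,1)$ and $p=R+\eps\theta$, and put $\phi=\phi(p)$ and
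$P=\P(\rk(X_p)<k)$. Then
\[ \phi\le\frac\gamma\eps,\qquad
   P\le\frac{\gamma(N-k)}{\eps\,d_{\min}},\qquad
   \gamma\le\eps+\frac{1-R}\theta\,\phi,\qquad
   \gamma\le\eps+\sqrt{2P}. \]
If the code is transitive then also $\gamma\le\eps+2\phi/(1-\phi)$.
\end{lem}

\begin{proof}
By \eqref{eq:area} we have $\gamma\theta=\int_R^1\phi(s)\,ds$. The integrand is
decreasing, which gives the first bound. If $\rk(X_p)<k$ then at least
$d_{\min}$ symbols are not recovered. The expected number of such symbols is
$(1-p)N\phi\le(N-k)\phi$, which gives the second.

For the others, note that $\gamma\le\eps+J/\theta$, where
\[ J=\int_p^1\phi(s)\,ds=\frac1N\,\E[k-\rk(X_p)]. \]
The third bound follows from $J\le(1-R)\phi$. If $R\le1/2$ then
$J\le\theta P$. If $R>1/2$ then $k-\rk(X_p)\le|V\setminus X_p|$, which has
second moment at most $(\theta N)^2+\theta N\le2(\theta N)^2$, so
$J\le\theta\sqrt{2P}$ by Cauchy--Schwarz. This gives the fourth bound. The last
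follows from the third if $R\ge1/2$, and from \eqref{eq:tail} and
$p\le2\theta$ otherwise.
\end{proof}

\section{The characterisation}\label{sec:char}

\subsection{Necessity}

We start with the lower bounds in Theorem \ref{thm:main}.

\begin{lem}\label{lem:nec}
We have $\beta\le\gamma$ and $\lambda\le4\sqrt\gamma$.
\end{lem}

\begin{proof}
The nullity $|A|-\rk(A)$ is increasing in $A$. So for any $L\subset V$,
\[ R|L|-\rk(L)\le\E\big[|X_R\cap L|-\rk(X_R\cap L)\big]
   \le\E\big[|X_R|-\rk(X_R)\big]=\gamma\theta N. \]
Next let $|O|\le1/\theta$ and $\eps>0$. If $\pi_u\in O$ then either
$|\tau_u-R|>\eps\theta$, or some $v\in O$ has $|U_v-R|\le\eps\theta$. Hence
\[ \lambda_\theta(u)\le\frac{\E|\tau_u-R|}{\eps\theta}+2\eps. \]
By \eqref{eq:gap} we obtain $\lambda\le2\gamma/\eps+2\eps$, and we optimise
over $\eps$.
\end{proof}

\subsection{Sufficiency}

When the locality is small, Theorem \ref{thm:sharp} shows that most
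coordinates have sharp thresholds. Without symmetry, these thresholds could
lie in different places. The next lemma shows that if many lie below $R$ then
the code is imbalanced. The idea is that the coordinates that are recovered
early are recovered almost entirely from one another.

\begin{lem}\label{lem:balance}
Suppose $R\le1/2$, and let
$\nu=\frac1{RN}\sum_u\int_0^Rh_u(1-h_u)\,dp$. Then
$\gamma^2\le2\beta+4\sqrt\nu$.
\end{lem}

\begin{proof}
Fix $\eta>0$ and $p\in(0,R]$. Write $X=X_p$, $h_u=h_u(p)$ and
$H(p)=\sum_uh_u$, and define
\[ L=\{u:h_u\ge\eta\},\qquad Y=\{y\in X:\ y\in L\text{ or }f_y(X)=1\}. \]
We will compare $|Y|$ with $|\cl(Y)|$. As $f_y(X)$ does not depend on $U_y$,
\begin{equation}\label{eq:Y}
\E|Y|=pH(p)+p\sum_{u\in L}(1-h_u)\le pH(p)+\frac R\eta\sum_uh_u(1-h_u).
\end{equation}

Suppose that $f_u(X)=1$ but $u\notin\cl(Y)$. Then $u\notin X$, as otherwise
$u\in Y$. Choose a circuit $K$ with $u\in K\subset X+u$. Since
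$u\notin\cl(Y)$, there is some $y\in K\cap(X\setminus Y)$. By the definition of
$Y$ we have $y\notin L$ and $y\notin\cl(X-y)$. On the other hand,
$y\in\cl(K-y)\subset\cl(X-y+u)$. It follows that $u\notin\cl(X-y)$, so
$D_yf_u(X)=1$.

For given $u$ and $y$, the probability that $y\in X$ and $D_yf_u(X)=1$ is
$pI_{uy}(p)$. Using $\sum_uI_{uy}=h_y'$, we obtain
\begin{equation}\label{eq:clY}
\E|\cl(Y)|\ge H(p)-R\sum_{y\notin L}h_y'(p).
\end{equation}

By the definition of $\beta$, we always have
$|Y|\ge\rk(\cl(Y))\ge R|\cl(Y)|-\beta RN$. Taking expectations and using
\eqref{eq:Y} and \eqref{eq:clY} gives
\[ (R-p)H(p)\le\beta RN+\frac R\eta\sum_uh_u(1-h_u)
   +R^2\sum_y\one_{h_y(p)<\eta}\,h_y'(p). \]
Each summand in the last sum has integral at most $\eta$. Therefore
\[ \int_0^R(R-p)H(p)\,dp\le R^2N\Big(\beta+\frac\nu\eta+\eta\Big). \]
The left side equals $\frac12\sum_u\E(R-\tau_u)_+^2$. By \eqref{eq:gap} and
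Cauchy--Schwarz, this is at least $\frac12\gamma^2R^2N$. Optimising over $\eta$
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Lemma \ref{lem:nec}. For the upper bound we may assume
$R=\theta$ by Lemma \ref{lem:dual}. Theorem \ref{thm:sharp} with $q=R$ gives
$\nu\le C/\log(2/\lambda)$, and Lemma \ref{lem:balance} gives
$\gamma\le\sqrt{2\beta}+2\nu^{1/4}$.
\end{proof}

\section{Symmetry}\label{sec:symm}

\subsection{Large stabiliser orbits}

For transitive codes all the functions $h_u$ coincide, so the area theorem
locates the threshold directly.

\begin{proof}[Proof of Theorem \ref{thm:trans}]
The dual of a transitive matroid is transitive, so we may assume $R=\theta$.
Write $h=h_u$ and $q=3R/2\le3/4$. As $\lambda_q\le\lambda$, Theorem
\ref{thm:sharp} gives
\[ \nu:=\frac1q\int_0^qh(1-h)\,dp\le\frac C{\log(2/\lambda)}. \]
By \eqref{eq:gap} we have $\gamma R=\int_0^Rh=\int_R^1(1-h)$.

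If $h(R)\le1/2$ then $\gamma R\le2q\nu=3R\nu$. Otherwise
$\int_R^q(1-h)\le2q\nu=3R\nu$, so $1-h(q)\le6\nu$ by monotonicity. Then
\eqref{eq:tail} gives $\int_q^1(1-h)\le12q\nu=18R\nu$. In both cases
$\gamma\le21\nu$, which proves the first inequality. The second follows from
\eqref{eq:orbit} and $\lambda\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intrans}]
By \eqref{eq:orbit} we have $\lambda\to0$. So by Theorem \ref{thm:main},
capacity is achieved if and only if $\beta\to0$. The function
$L\mapsto R|L|-\rk(L)$ is supermodular, so the union of two maximisers is again
a maximiser. The union of all maximisers is invariant under $G$. Thus the
maximum that defines $\beta$ is attained on a union of orbits.
\end{proof}

\subsection{Sharpness examples}

We write $M_{j,n}$ for the uniform matroid of rank $j$ on $n$ elements, which
is the matroid of a Reed--Solomon code. The first two examples show that
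neither condition in Theorem \ref{thm:main} implies the other.

\begin{example}
Let $n\ge4j$ and consider $M_{j,n}\oplus M_{3j,n}$, so that $\theta=2j/n$. The
pivot of each element is uniform on the other $n-1$ elements of its summand,
so $\lambda\le1/j$. Taking $L$ to be the first summand gives $\beta\ge1/4$.
\end{example}

\begin{example}\label{eg:short}
Let $n\ge2j$ and consider a direct sum of any number of copies of $M_{j,n}$.
It is transitive, with $\beta=0$, $\theta=j/n$ and $\Delta=n-1$. Its gap is
\[ \gamma=\frac1j\,\E\big(j-\Bin(n,j/n)\big)_+=\Theta(j^{-1/2})
   =\Theta\big((\theta\Delta)^{-1/2}\big). \]
So no constant lower bound on $\theta\Delta$ guarantees capacity, however long
the code is. The duals give the same conclusion at high rates.
\end{example}

Our final example shows that the average over $u$ in Theorem \ref{thm:sharp}
cannot be dropped.

\begin{example}\label{eg:paths}
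Consider the cycle matroid of the graph formed by an edge $u$ and $t$
internally disjoint paths of length two between its ends. Let $q=t^{-1/2}$. The
pivot of $u$ is uniform on the other $2t$ edges, so
$\lambda_q(u)\le1/(2\sqrt t)$. However, $h_u(p)=1-(1-p^2)^t$, so as
$t\to\infty$,
\[ \frac1q\int_0^qh_u(1-h_u)\,dp\ \to\ \int_0^1e^{-x^2}(1-e^{-x^2})\,dx>0. \]
\end{example}

\section*{Concluding remarks}

We do not know the true dependence of the gap on the locality. For transitive
matroids our upper bound is logarithmic, whereas Example \ref{eg:short} has
$\gamma=\Theta(\sqrt\lambda)$. The logarithm arises in Lemmas \ref{lem:low} and
\ref{lem:plant}, both of which lose a factor exponential in the size of the
planted set. It would be interesting to decide whether a polynomial bound holds
for all matroids.

Theorem \ref{thm:main} characterises capacity under block decoding only when
the minimum distance is $\Omega(N-k)$. In general, a few codewords of small
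weight can prevent block decoding without affecting $\gamma$ asymptotically, so
a third condition is needed.

Finally, one may ask for a similar characterisation on channels with errors.
Our proof uses the fact that a recovered symbol is exactly as useful as a
received one, and it does not apply when symbols are only partly known.

\end{document}
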